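\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\newtheorem*{problem_t}{Topological Bernstein problem}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
 {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title{The topological Bernstein theorem fails in $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
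For all integers $n\geq 4$ and $m\geq 2$, we construct a properly embedded minimal hypersurface $M\subset\R^{n+1}$ such that:
\begin{itemize}
\item[(1)] $M$ is diffeomorphic to $\R^n$ and topologically unknotted;
\item[(2)] $M$ has Euclidean volume growth, with density $m$ at infinity;
\item[(3)] its tangent cone at infinity is a union of $m$ hyperplanes;
\item[(4)] $M$ has bounded curvature and is Lipschitz normally embedded.
\end{itemize}
Hence trivial topology and Euclidean volume growth do not force flatness once $n\geq4$. They do force it for $n=2$, by a theorem of Schoen and Simon, and to our knowledge counterexamples were previously available only for $n\geq 8$. The case $n=3$ remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An entire minimal graph in $\R^{n+1}$ is a properly embedded copy of $\R^n$ with Euclidean volume growth, that is, its volume in the ball of radius $r$ is $O(r^n)$. We study whether these properties alone are enough for Bernstein's theorem.

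\begin{problem_t}
Let $M\subset\R^{n+1}$ be a properly embedded minimal hypersurface that is diffeomorphic to $\R^n$ and has Euclidean volume growth. Must $M$ be a hyperplane?
\end{problem_t}

The catenoid and the helicoid show that both hypotheses are needed. For $n\geq 8$ the graphs of Bombieri, De Giorgi and Giusti \cite{BDG} are counterexamples. For $n=2$ we have the following:

\begin{theorem}[Schoen--Simon \cite{SS83}]\label{thm:SS}
A connected, simply connected, properly embedded minimal surface in $\R^3$ with quadratic area growth is a plane.
\end{theorem}

As far as we know, the problem has been open for $3\leq n\leq 7$; we believe that the case $n=3$ goes back to Colding and Minicozzi (cf.\ the survey \cite{CM}). In this range a counterexample cannot be a graph \cite{Simons}, and for $n\leq6$ it cannot be stable \cite{SS81}. Hsiang \cite{Hsiang} found non-flat minimal cones in $\R^5$ that are homeomorphic to $\R^4$, but they are singular. Cui \cite{Cui} recently showed that some cones of this kind, in much higher dimensions, minimize area. On the rigidity side, Aryan and McWeeney \cite{AM} proved that a connected properly embedded minimal hypersurface in a slab of $\R^4$ with $H_2(M;\Z_2)=0$ is flat.

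Our starting point is the work of Sampaio and da Silva \cite{SdS} on parametric forms of Moser's Bernstein theorem. They asked whether a minimal hypersurface that is bi-Lipschitz homeomorphic to $\R^n$ is flat. They proved flatness for minimal submanifolds that are definable in an o-minimal structure, are Lipschitz normally embedded (LNE) at infinity, and have a linear tangent cone at infinity. A set bi-Lipschitz homeomorphic to $\R^n$ has trivial topology, has Euclidean volume growth and is LNE. We prove that these three properties together do not imply flatness, already in $\R^5$.

\begin{customthm}{\ref{main_thm}}
Let $n\geq4$ and $m\geq2$ be integers, and let $X=\R^{n-1}\times\{\zeta\in\C;\ \re\zeta^m=0\}$. There is a smooth, properly embedded minimal hypersurface $M\subset\R^{n+1}$ without boundary such that:
\begin{enumerate}
\item $M$ is diffeomorphic to $\R^n$, and a homeomorphism of $\R^{n+1}$ takes $M$ onto a hyperplane;
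\item $\theta^n(M)=m$, and $\Hm^n(M\cap B_r(p))\leq m\mu_nr^n$ for every ball $B_r(p)$;
\item $M$ is at finite Hausdorff distance from $X$, so $C(M,\infty)=X$;
\item $M$ has bounded second fundamental form and is LNE.
\end{enumerate}
\end{customthm}

Here $\mu_n$ is the volume of the unit ball of $\R^n$, $\theta^n(M)$ is the density at infinity and $C(M,\infty)$ is the tangent cone at infinity. The theorem settles the problem for $n=4,5,6,7$. It also shows that the topology of $M$ gives no bound on its density, and that the curvature estimate behind Theorem \ref{thm:SS} has no analogue for $4$-balls (Corollary \ref{cor:balls}).

The idea is as follows. The product of Scherk's singly periodic surface with $\R^2$ desingularizes two hyperplanes that cross along $\R^3$. It has infinite topology because it meets this $\R^3$ in infinitely many parallel planes. A helicoid looks like such a stack of planes far from its axis, but it is a single topological plane. We therefore desingularize along a helicoid instead. The main tool is a Dirichlet problem over one side of the helicoid (Theorem \ref{thm:dirichlet}); $M$ is the union of $2m$ congruent copies of the graph of its solution.

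Several ingredients have precedents. Assembling reflected solutions of a boundary problem goes back to Schwarz and was used by Lawson \cite{Lawson}. The untwisted models with $2m$ wings are Karcher's saddle towers \cite{Karcher}. Other higher-dimensional Scherk hypersurfaces were constructed by Pacard \cite{Pacard} and by Choe and Hoppe \cite{CH1}. Symmetries that vary from point to point, like those of the helicoid, were used in \cite{CH2} to prove minimality. Del Pino, Musso and Pacard \cite{dPMP} used odd reflection across a helicoid for the Allen--Cahn equation.

We do not settle the case $n=3$. Our examples are also not bi-Lipschitz homeomorphic to $\R^n$, so they do not answer the question of \cite{SdS} itself (see Subsection \ref{subsec:remarks}).

\section{Preliminaries}

\subsection{Density, tangent cones and normal embedding}

\begin{definition}
Let $M\subset\R^{n+1}$ be a closed, unbounded set. Its {\bf density at infinity} is
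$$\theta^n(M)=\lim_{r\to+\infty}\frac{\Hm^n(M\cap B_r(0))}{\mu_nr^n},$$
when the limit exists. Its {\bf tangent cone at infinity} $C(M,\infty)$ is the set of limits of sequences $p_j/r_j$ with $p_j\in M$ and $r_j\to+\infty$. We call $M$ {\bf LNE} if, for some constant $C$, any $p,p'\in M$ are joined by a path in $M$ of length at most $C|p-p'|$.
\end{definition}

For a stationary integral $n$-varifold, the mass ratio in $B_r(p)$ is nondecreasing in $r$. If such varifolds converge, then their supports converge locally in the Hausdorff sense, and the limit has density at least $1$ on its support (see \cite{Simon}). We also need the following:

\begin{theorem}[Allard \cite{Allard}; see {\cite[\S24]{Simon}}]\label{thm:allard}
There are $\varepsilon_0,\gamma\in(0,1)$ and $C>0$ with the following property. Let $V$ be a stationary integral $4$-varifold in $B_r(p)\subset\R^5$, with $p\in\operatorname{spt}V$ and mass at most $(1+\varepsilon_0)\mu_4r^4$. Then, in $B_{\gamma r}(p)$, the support of $V$ coincides with the graph over a hyperplane of a smooth function $f$ with $|Df|\leq1$ and $|D^2f|\leq C/r$.
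\end{theorem}

\subsection{The minimal surface equation}

We write
$$\M v=(1+|Dv|^2)\Delta v-D^2v(Dv,Dv)$$
and call $v$ a {\bf solution} if $\M v=0$. The following facts are classical.

\begin{itemize}
\item[(a)] The Dirichlet problem on a ball is solvable for continuous data. The comparison principle holds, and two ordered solutions on a connected open set that agree at a point are equal \cite[Chapters 10 and 16]{GT}.
\item[(b)] A solution $v\geq0$ on $B_r(z)$ satisfies $|Dv(z)|\leq C\exp(Cv(z)/r)$, where $C$ depends only on the dimension \cite{BDM}. Hence a bound on the oscillation gives interior bounds on all derivatives, and locally bounded sequences of solutions subconverge smoothly.
\item[(c)] A Lipschitz solution with smooth data on a smooth portion of the boundary is smooth up to that portion. The local estimates depend only on the Lipschitz constant, the boundary and the data (see \cite[Chapter 4]{LU} and \cite[Chapter 6]{GT}).
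\end{itemize}

A continuous function $v$ on an open set $G$ is a {\bf subsolution} if, on every ball $B\Subset G$, it lies below the solution with the same boundary values. Replacing $v$ on $B$ by that solution gives another subsolution, its {\bf lift}. The maximum of two subsolutions is a subsolution. By (a), we also have:
\begin{itemize}
\item[(d)] If $v$ is a subsolution and $h$ is smooth with $\M h<0$, then $v-h$ has no interior local maximum.
\end{itemize}

\begin{lemma}\label{lem:touch}
Let $G$ be a connected open set and let $\ell$ be an affine function. Let $v_j\geq0$ be solutions whose domains contain any given compact subset of $G$ for large $j$. Suppose that $\liminf v_j\geq\ell$ pointwise on $G$, and that $v_j(z_j)\to\ell(z)$ for some $z_j\to z\in G$. Then $v_j\to\ell$ pointwise on $G$.
\end{lemma}

\begin{proof}
Let $Q\subset G$ be compact and set $A=1+\max_Q|\ell|$. By (b), for large $j$, the gradient of $v_j$ is uniformly bounded at those points of a fixed neighbourhood of $Q$ where $v_j\leq A+1$. Integrating along segments, we find $\rho=\rho(Q)>0$ such that, if $z'\in Q$ and $v_j(z')\leq A$, then $v_j\leq A+1$ on $B_{2\rho}(z')$.

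Suppose that $z_j'\to z'$ in $Q$ and $v_j(z_j')\to\ell(z')$. Then the $v_j$ are eventually uniformly bounded on $B_\rho(z')$. Every subsequential limit there is a solution that lies above $\ell$ and touches it at $z'$, so it equals $\ell$. Thus $v_j\to\ell$ on $B_\rho(z')$. Since $\rho$ depends only on $Q$, the set where $v_j\to\ell$ is nonempty, open and closed in $G$.
\end{proof}

\subsection{The helicoid}

Write the points of $\R^3=\C\times\R$ as $q=(w,t)$, and define real functions $s$ and $\phi$ by
$$s+i\phi=e^{-it}w.$$
Then $(s,\phi,t)$ are global smooth coordinates on $\R^3$. The helicoid is $H=\{\phi=0\}$. We set $\Omega=\{\phi>0\}$ and $d(q)=\operatorname{dist}(q,H)$. Moving $q$ in the $t$-direction shows that $d\leq\pi/2$.

Consider the isometries
$$S_\tau(w,t)=(e^{i\tau}w,\,t+\tau),\qquad R_\tau(w,t)=(e^{2i\tau}\bar w,\,2\tau-t).$$
The first is a screw motion. The second is the half-turn about the line $H\cap\{t=\tau\}$. They satisfy
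\begin{equation}\label{eq:sym}
\phi\circ S_\tau=\phi,\qquad \phi\circ R_\tau=-\phi,\qquad R_\tau=S_{2\tau}R_0=R_0S_{-2\tau}.
\end{equation}

The defining function $\phi/\sqrt{1+|w|^2}$ has bounded derivatives of every order, and its gradient has length $1$ on $H$. So $H$ is uniformly smooth and has a tubular neighbourhood of some fixed radius $\delta_0>0$. Let $\pm\kappa$ be the principal curvatures of $H$ at the nearest point. On $\{0<d<\delta_0\}$ we have
\begin{equation}\label{eq:d}
|Dd|=1,\qquad \Delta d=-\frac{2\kappa^2d}{1-\kappa^2d^2}\leq0.
\end{equation}

The angle $\vartheta=\arg(e^{-it}w)\in(0,\pi)$ is smooth on $\Omega$. Locally $\vartheta=\arg w-t$, so
\begin{equation}\label{eq:theta}
\Delta\vartheta=0,\qquad |D\vartheta|^2=1+|w|^{-2}\geq1,\qquad D^2\vartheta(D\vartheta,D\vartheta)=0.
\end{equation}

Let $f$ be either $d$ or $\vartheta$, and put $a=|Df|$. In both cases $D^2f(Df,Df)=0$. Hence a function $h(q,x)=g(x)+\psi(f(q))$, with $x\in\R$, satisfies
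\begin{equation}\label{eq:sep}
\M h=(1+a^2\psi'^2)g''+(1+g'^2)a^2\psi''+(1+g'^2+a^2\psi'^2)\psi'\Delta f.
\end{equation}

\section{A Dirichlet problem over one side of the helicoid}

Let $D=\Omega\times\R\subset\R^4$, with points $(q,x)$. For $\varepsilon>0$ we set
$$D_\varepsilon=\{(q,x)\in\overline D;\ \max\{d(q),|x|\}\geq\varepsilon\}.$$

\begin{theorem}\label{thm:dirichlet}
Let $k>0$ and $K=4k^2+2$. There is $u\in C(\overline D)\cap C^\infty(D)$ with
$$\M u=0\ \text{ in }D,\qquad u=k|x|\ \text{ on }\partial D,$$
that has the following properties:
\begin{enumerate}
\item $u(S_\tau q,x)=u(q,x)=u(q,-x)$, and $u$ is $k$-Lipschitz in $x$;
\item $0<u-k|x|\leq K$ in $D$, and $u-k|x|\to0$ uniformly, both as $d\to0$ and as $|x|\to\infty$;
\item for each $\varepsilon>0$, the function $u$ is smooth up to the boundary on $D_\varepsilon$, and there $|Du|+|D^2u|\leq C_\varepsilon$ and $u\geq c_\varepsilon>0$;
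\item $u/d\to+\infty$ uniformly as $d\to0$.
\end{enumerate}
\end{theorem}

Property (4) says that the graph becomes vertical along the crease of the boundary data. This is what will make the reflected copies close up smoothly.

\begin{proof}
We use Perron's method. Let $\mathcal S$ be the set of subsolutions $v$ on $D$ such that $v-k|x|$ is nonnegative and compactly supported in $D$. It contains $k|x|$, and it is closed under maxima and lifts. Put $u=\sup_{v\in\mathcal S}v$.

\begin{claim}\label{claim:barriers}
We have $u\leq k|x|+K$. Moreover, for every $\varepsilon>0$ there is $A_\varepsilon$ such that
\begin{equation}\label{eq:bdry}
u\leq k|x|+k\varepsilon+A_\varepsilon d\ \text{ in }D,\qquad
u\leq k|x|+A_\varepsilon d\ \text{ where }|x|\geq\varepsilon.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:barriers}]
Let
$$h=k\sqrt{x^2+16k^2}+\tfrac12\vartheta(\pi-\vartheta).$$
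In the notation of \eqref{eq:sep}, we have $0<g''\leq1/4$, $|\psi'|\leq\pi/2$ and $\psi''=-1$. By \eqref{eq:theta},
$$\M h\leq a^2\left(\frac{1+\pi^2/4}{4}-1\right)<0.$$
Let $v\in\mathcal S$. Since $h\geq k|x|$, we have $v\leq h$ outside a compact subset of $D$. By (d), $v\leq h\leq k|x|+K$ everywhere.

Next, choose a smooth function $g$ with $k|x|\leq g\leq k|x|+k\varepsilon$ and $g=k|x|$ for $|x|\geq\varepsilon$. Let $\nu=1+2\sup|g''|$, and set
$$\psi(d)=\frac1\nu\log(1+\beta d),\qquad \delta=\frac{e^{\nu K}-1}{\beta}.$$
Then $\psi(\delta)=K$ and $\psi''=-\nu\psi'^2$. Fix $\beta$ so large that $\delta<\delta_0$ and $\psi'\geq\beta e^{-\nu K}/\nu\geq1$ on $[0,\delta]$. By \eqref{eq:d} and \eqref{eq:sep}, on $\{0<d<\delta\}$ we have
$$\M\big(g+\psi(d)\big)\leq(2\sup|g''|-\nu)\psi'^2<0.$$
Every $v\in\mathcal S$ satisfies $v\leq g+\psi(d)$ where $d\geq\delta$, and also outside a compact set. By (d), this inequality holds on all of $D$. This gives \eqref{eq:bdry} with $A_\varepsilon=\beta/\nu$.
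\end{proof}

The usual Perron argument \cite[\S2.8]{GT} needs only (a), (b) and local boundedness, so $u$ is a smooth solution in $D$. By \eqref{eq:bdry}, $u-k|x|\to0$ uniformly as $d\to0$. Thus $u$ extends continuously to $\overline D$ with the required boundary values. If $u=k|x|$ at a point of $D$, then (a) gives $u\equiv kx$ or $u\equiv-kx$, contradicting $u\geq k|x|$.

The class $\mathcal S$ is invariant under $S_\tau$ and under $x\mapsto-x$, and hence so is $u$. If $v\in\mathcal S$ and $b\in\R$, then $\max\{k|x|,\,v(q,x+b)-k|b|\}$ belongs to $\mathcal S$. Therefore $u(q,x+b)\leq u(q,x)+k|b|$, which proves (1).

To finish (2), suppose that
$$\lambda=\limsup_{x\to+\infty}\ \sup_{q\in\Omega}\,\big(u(q,x)-kx\big)>0.$$
Choose $(q_j,x_j)$ with $x_j\to+\infty$ and $u(q_j,x_j)-kx_j\to\lambda$. By \eqref{eq:bdry}, we may assume that $d(q_j)\to d_*\in(0,\pi/2]$. The functions $u(q_j+q,x_j+x)-kx_j$ subconverge on $B_{d_*}(0)$ to a solution that lies below $kx+\lambda$ and touches it at $0$. So the limit is $kx+\lambda$. This contradicts the bound $u-kx\leq A_1d$ near the end of the shortest segment from $q_j$ to $H$. Thus (2) holds.

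We now prove (3). Where $d\geq\varepsilon/2$, the oscillation of $u$ on balls of radius $\varepsilon/4$ is bounded by (2). Where $d<\varepsilon/2$ and $|x|\geq\varepsilon$, the oscillation on the ball of radius $d/2$ is at most $C_\varepsilon d$, by \eqref{eq:bdry} with $\varepsilon/2$ in place of $\varepsilon$. So (b) bounds $|Du|$ on $D_\varepsilon$, for every $\varepsilon$. Since $H$ is uniformly smooth, (b) and (c) then give smoothness up to the boundary and the bound on $D^2u$.

If $\inf_{D_\varepsilon}u=0$, there are points with $u(q_j,x_j)\to0$, $x_j\to0$ and $d(q_j)\geq\varepsilon$. Lemma \ref{lem:touch} with $\ell=0$ gives $u(q_j+q,x)\to0$ on $B_\varepsilon(0)$. This contradicts $u\geq k|x|$, so (3) holds.

Finally, we prove (4). Suppose that
$$\Lambda=\lim_{\delta\to0^+}\ \inf_{D\cap\{d\leq\delta\}}\frac ud<+\infty.$$
Choose $(q_j,x_j)\in D$ with $d_j=d(q_j)\to0$ and $u(q_j,x_j)/d_j\to\Lambda$. Since $k|x_j|\leq u(q_j,x_j)$, we may assume that $x_j/d_j$ converges. Write $q_j=q_j^*+d_jO_je_3$, where $q_j^*\in H$ is the nearest point and $O_j$ is a rotation. Define
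$$v_j(\xi,x)=\frac1{d_j}\,u\big(q_j^*+d_jO_j\xi,\ d_jx\big).$$
As $H$ is uniformly smooth, the domains of these solutions eventually contain each compact subset of $G=\{\xi_3>0\}\subset\R^4$, and $d(q_j^*+d_jO_j\xi)/d_j\to\xi_3$ on $G$. The definition of $\Lambda$ gives $\liminf v_j\geq\Lambda\xi_3$ on $G$, while $v_j(e_3,x_j/d_j)\to\Lambda$. By Lemma \ref{lem:touch}, $v_j\to\Lambda\xi_3$ on all of $G$. But $v_j\geq k|x|$, which is a contradiction at $(e_3,x)$ when $k|x|>\Lambda$.
\end{proof}

\section{Counterexamples to the topological Bernstein theorem}

\begin{theorem}\label{main_thm}
Let $n\geq4$ and $m\geq2$ be integers, and let $X=\R^{n-1}\times\{\zeta\in\C;\ \re\zeta^m=0\}$. There is a smooth, properly embedded minimal hypersurface $M\subset\R^{n+1}$ without boundary such that:
\begin{enumerate}
\item $M$ is diffeomorphic to $\R^n$, and a homeomorphism of $\R^{n+1}$ takes $M$ onto a hyperplane;
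\item $\theta^n(M)=m$, and $\Hm^n(M\cap B_r(p))\leq m\mu_nr^n$ for every ball $B_r(p)$;
\item $M$ is at finite Hausdorff distance from $X$, so $C(M,\infty)=X$;
\item $M$ has bounded second fundamental form and is LNE.
\end{enumerate}
\end{theorem}

\begin{proof}
All the conclusions pass from $M$ to $\R\times M$ (for (2), use Fubini's theorem). So we take $n=4$.

Write the points of $\R^5=\R^3\times\C$ as $(q,\zeta)$, with $\zeta=y+ix$. The set $\{\re\zeta^m=0\}$ divides $\C$ into the closed sectors
$$V_j=\left\{\rho e^{i\alpha};\ \rho\geq0,\ \left|\alpha-\frac{j\pi}m\right|\leq\frac\pi{2m}\right\},\qquad j\in\Z/2m\Z.$$
Let $L_j$ be the ray $V_j\cap V_{j+1}$. We have $V_0=\{y\geq k|x|\}$, where $k=\cot(\pi/2m)$. Let $u$ be given by Theorem \ref{thm:dirichlet} for this $k$. The isometry
$$T(q,\zeta)=(R_0q,\,e^{i\pi/m}\zeta)$$
has order $2m$. We define
$$P_0=\{(q,\,u(q,x)+ix);\ (q,x)\in\overline D\},\qquad P_j=T^jP_0,\qquad M=\bigcup_jP_j.$$

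Put $\Omega_j=\{(-1)^j\phi>0\}$. The boundary of $P_j$ is $H\times\partial V_j$. By Theorem \ref{thm:dirichlet}(2), the rest of $P_j$ lies in $\Omega_j\times\operatorname{int}V_j$. So $P_j\cap P_{j+1}=H\times L_j$, and non-adjacent pieces meet only along the surface
$$E=H\times\{0\}.$$
The set $M$ is closed. By \eqref{eq:sym} and Theorem \ref{thm:dirichlet}(1), it is invariant under $(q,\zeta)\mapsto(S_\tau q,\zeta)$.

\begin{claim}\label{claim:reflect}
$M\setminus E$ is a smooth embedded minimal hypersurface.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:reflect}]
It is enough to consider a point $p=(q,\zeta)$ with $q\in H$ and $\zeta\in L_0\setminus\{0\}$. Near $p$ we have $M=P_0\cup P_1$. By Theorem \ref{thm:dirichlet}(3), both pieces are smooth there up to their common boundary $H\times L_0$.

Let $\tau$ be the $t$-coordinate of $q$, and consider the isometry
$$\iota(q',\zeta')=\big(R_\tau q',\,e^{i\pi/m}\overline{\zeta'}\big)=T\big(S_{-2\tau}q',\,\overline{\zeta'}\big).$$
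By the second expression and Theorem \ref{thm:dirichlet}(1), $\iota(P_0)=P_1$. By the first, $\iota$ fixes $p$ and preserves $H\times L_0$.

The normal space of $H\times L_0$ at $p$ is spanned by $(\nu_H(q),0)$ and $(0,i\zeta)$, where $\nu_H$ is the unit normal of $H$. The differential of $\iota$ reverses both vectors. Indeed, $R_\tau$ is a half-turn about a line of $H$ through $q$, and $\zeta'\mapsto e^{i\pi/m}\overline{\zeta'}$ is the reflection in the line containing $L_0$. Hence the inward conormals of $P_0$ and $P_1$ at $p$ are opposite.

Although $\iota$ depends on $p$, this conclusion holds at every such point. So $P_0\cup P_1$ is locally the graph of a $C^1$ function that solves the minimal surface equation on both sides of a smooth hypersurface. That function is a weak solution, and is therefore smooth.
\end{proof}

We next record two volume estimates. Let
$$U^+=\{q\in\Omega,\ y>u(q,x)\},\qquad U^-=\{q\in\Omega,\ k|x|<y<u(q,x)\},$$
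and let $W^\pm=\bigcup_jT^jU^\pm$. Both unions are disjoint.

\begin{claim}\label{claim:volume}
For every ball $B\subset\R^5$,
\begin{align}
\Hm^4(M\cap B)&\leq\Hm^4((H\times\C)\cap B)+\Hm^4(W^+\cap\partial B),\label{eq:small}\\
\Hm^4(M\cap B)&\leq\Hm^4(X\cap B)+\Hm^4(W^-\cap\partial B).\label{eq:large}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:volume}]
Extend the unit normal of the graph of $u$ to $\Omega\times\C$, independently of $y$. Since $\M u=0$, this is a smooth, divergence-free unit vector field. Apply the divergence theorem to it on $U^\pm\cap B\cap\{d>\varepsilon\}$. It shows that $\Hm^4(P_0\cap B\cap\{d>\varepsilon\})$ is at most the measure of the remaining boundary of that set.

For $U^+$, the remaining boundary consists of a part on $\partial B$ and a part on $(\Omega\cap\{d=\varepsilon\})\times V_0$. For $U^-$, there is also a part on $\Omega\times\partial V_0$, while the part on $\{d=\varepsilon\}$ has measure tending to $0$ by Theorem \ref{thm:dirichlet}(2). Letting $\varepsilon\to0$, we obtain
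\begin{align*}
\Hm^4(P_0\cap B)&\leq\Hm^4((H\times V_0)\cap B)+\Hm^4(U^+\cap\partial B),\\
\Hm^4(P_0\cap B)&\leq\Hm^4((\Omega\times\partial V_0)\cap B)+\Hm^4(U^-\cap\partial B).
\end{align*}
Apply these inequalities to the balls $T^{-j}B$ and sum over $j$. Up to null sets, the sets $H\times V_j$ partition $H\times\C$, and the sets $\Omega_j\times\partial V_j$ partition $X$. The claim follows.
\end{proof}

\begin{claim}\label{claim:edge}
$M$ is a smooth embedded minimal hypersurface with bounded second fundamental form.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:edge}]
Let $\omega(r)=\sup_{D\cap\{d\leq r\}}d/u$. By Theorem \ref{thm:dirichlet}(4), $\omega(r)\to0$ as $r\to0$. Let $p\in E$. On $U^+$ we have $u<y\leq|\zeta|$, and $T$ preserves both $d$ and $|\zeta|$. Therefore
$$d\leq\omega(r)\,r\quad\text{on }W^+\cap\partial B_r(p).$$
So this set lies within distance $(\omega(r)+Cr)r$ of the tangent hyperplane of $H\times\C$ at $p$, and its measure is $o(r^4)$. By \eqref{eq:small},
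\begin{equation}\label{eq:one}
\Hm^4(M\cap B_r(p))\leq(1+o(1))\mu_4r^4\quad\text{as }r\to0,\ \text{uniformly in }p\in E.
\end{equation}

Let $E_\rho$ be the $\rho$-neighbourhood of $E$. Since $E$ is two-dimensional, \eqref{eq:one} shows that the volume of $M\cap E_\rho$ in any fixed ball is $O(\rho^2)$. Given a smooth, compactly supported vector field, multiply it by a cutoff function that vanishes near $E$, equals $1$ outside $E_\rho$, and has gradient $O(1/\rho)$. The first variation of $M$ along the product is zero by Claim \ref{claim:reflect}. It differs by $O(\rho)$ from the first variation along the given field. Hence $M$, with multiplicity one, is a stationary integral varifold in $\R^5$, and its support is $M$.

By \eqref{eq:one} and Theorem \ref{thm:allard}, there is $r_0>0$ such that $M\cap B_{r_0}(p)$ is a single smooth graph for every $p\in E$, with gradient at most $1$ and uniformly bounded curvature. By Theorem \ref{thm:dirichlet}(2), there is $\varepsilon_1>0$ such that
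\begin{equation}\label{eq:away}
P_0\setminus E_{r_0/4}\ \text{ lies over }\ D_{2\varepsilon_1}.
\end{equation}
The curvature of this part is bounded by Theorem \ref{thm:dirichlet}(3).
\end{proof}

As $M$ is closed, it is properly embedded. We now verify the four items.

\medskip
\noindent\emph{Proof of} (1). We compare $M$ with the explicit hypersurface
$$M^*=\{(q,\zeta);\ \phi(q)=\re\zeta^m\},$$
which is invariant under $T$. On $V_0\setminus\{0\}$ we have
$$\partial_y\re\zeta^m=m|\zeta|^{m-1}\cos\big((m-1)\arg\zeta\big)>0.$$
So, for each $x$, the function $y\mapsto\re(y+ix)^m$ increases strictly from $0$ to $+\infty$ on $[k|x|,+\infty)$. Hence $M^*\cap(\R^3\times V_0)$ is the graph of a continuous function $u^*$ on $\overline D$, with $u^*=k|x|$ on $\partial D$ and $u^*>k|x|$ in $D$.

Define a map $F$ on $\overline\Omega\times V_0$ that changes only $y$. Over a point of $D$, it maps $[k|x|,u]$ affinely onto $[k|x|,u^*]$ and translates $[u,+\infty)$ onto $[u^*,+\infty)$. Over a point of $\partial D$, it is the identity. Both $F$ and its inverse move points by at most $|u-u^*|$, so they are continuous over $\partial D$ as well. Thus $F$ is a homeomorphism of $\overline\Omega\times V_0$ that fixes the boundary pointwise.

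Extend $F$ by $T^jFT^{-j}$ on $\overline\Omega_j\times V_j$, and by the identity elsewhere. This gives a homeomorphism of $\R^5$ that preserves $q$ and takes $M$ onto $M^*$. In the coordinates $(s,\phi,t,\zeta)$, the set $M^*$ is an entire graph over $(s,t,\zeta)$. So a homeomorphism of $\R^5$ takes $M$ onto a hyperplane, and the slice $N=M\cap\{t=0\}$ is homeomorphic to $\R^3$.

It remains to exclude an exotic smooth structure. The generator of $S_\tau$ is tangent to $M$ and has $t$-component $1$. Therefore $N$ is a smooth $3$-manifold, and $((q,\zeta),\tau)\mapsto(S_\tau q,\zeta)$ is a diffeomorphism from $N\times\R$ onto $M$. Homeomorphic smooth $3$-manifolds are diffeomorphic \cite{Moise,Munkres}, so $M$ is diffeomorphic to $\R^3\times\R$.

\medskip
\noindent\emph{Proof of} (3). By Theorem \ref{thm:dirichlet}(2), the Hausdorff distance between $P_j$ and $\overline\Omega_j\times\partial V_j$ is at most $K$. The union of the latter sets is the cone $X$.

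\medskip
\noindent\emph{Proof of} (2). The set $W^-$ lies within distance $K$ of $X$, which is a union of $m$ hyperplanes. By \eqref{eq:large},
$$\Hm^4(M\cap B_R(0))\leq m\mu_4R^4+O(R^3),$$
so $\theta^4(M)\leq m$. By (3), every subsequential varifold limit of $R^{-1}M$ as $R\to+\infty$ has support $X$, and its density there is at least $1$. Hence $\theta^4(M)=m$, and $R^{-1}M$ converges to $X$ with multiplicity one. The bound in an arbitrary ball follows from monotonicity, because the density at infinity does not depend on the centre.

\medskip
\noindent\emph{Proof of} (4). By Claim \ref{claim:edge}, only the LNE property remains. Let $d_M$ be the inner distance of $M$, and let $p,p'\in M$.

We first treat large distances. Consider the convex sets $X_j=\R^3\times\{\zeta\in L_j;\ |\zeta|\geq1\}$. The map $(q,k|x|+ix)\mapsto(q,u(q,x)+ix)$ and its conjugates by powers of $T$ fit together to give continuous maps $\Psi_j\colon X_j\to M$. These maps move points by at most $K$, and they fix the points with $q\in H$. They are Lipschitz by Theorem \ref{thm:dirichlet}(3).

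Since $u$ is Lipschitz in $x$, paths of uniformly bounded length in $M$ join $p$ to some point $\Psi_j(q,\zeta)$, and $p'$ to some point $\Psi_l(q',\zeta')$. If $j=l$, we join these two points by the image of a segment. If $j\neq l$, then $|\zeta|+|\zeta'|\leq C|\zeta-\zeta'|$. In this case choose $q^*\in H$ with $|q-q^*|\leq\pi/2$. We go inside $\Psi_j(X_j)$ to $(q^*,\zeta/|\zeta|)$, then along two unit segments of $M$ through $(q^*,0)$ to $(q^*,\zeta'/|\zeta'|)$, and finish inside $\Psi_l(X_l)$. In both cases,
$$d_M(p,p')\leq C(1+|p-p'|).$$

It is now enough to consider pairs with $|p-p'|$ below a small fixed constant. If $p\in E_{r_0/2}$, both points lie in one of the graphs found in Claim \ref{claim:edge}, and $d_M(p,p')\leq\sqrt2\,|p-p'|$.

Otherwise we may assume that $p\in P_0\setminus E_{r_0/2}$. By \eqref{eq:away} and Theorem \ref{thm:dirichlet}(3), $|\zeta|$ has a positive lower bound on $M\setminus E_{r_0/4}$. So $p'\in P_{-1}\cup P_0\cup P_1$.

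Suppose that $p'\in P_0$. As $\partial D$ is uniformly smooth, the base points of $p$ and $p'$ are joined in $\overline D$ by a path of length at most $C|p-p'|$. This path stays in $D_{\varepsilon_1}$, where $Du$ is bounded, so its lift to $P_0$ has comparable length.

Suppose that $p'\in P_{\pm1}$. The $q$-coordinates of $p$ and $p'$ lie on opposite closed sides of $H$, so $d\leq|p-p'|$ at $p'$. Move the $q$-coordinate of $p'$ to the nearest point of $H$, and lift this segment to $P_{\pm1}$. We obtain a path of length at most $C|p-p'|$ that ends at a point $p''\in H\times\partial V_{\pm1}$. Since $p''$ is close to $p$ and $|\zeta|$ is bounded below, the $\zeta$-coordinate of $p''$ lies on the ray $V_0\cap V_{\pm1}$. Thus $p''\in P_0$, and the previous case applies.
\end{proof}

\subsection{Some direct consequences}

The density at infinity is invariant under rigid motions and dilations. Letting $m$ vary, we obtain:

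\begin{corollary}
For every $n\geq4$, there are infinitely many pairwise non-similar, properly embedded minimal hypersurfaces in $\R^{n+1}$ that are diffeomorphic to $\R^n$ and have Euclidean volume growth. Their densities at infinity are unbounded.
\end{corollary}

Properly embedded minimal disks with bounded area in a convex domain of $\R^3$ satisfy an interior curvature estimate \cite{SS83}. The analogous statement in $\R^5$ is false, and the limit can be singular in codimension one.

\begin{corollary}\label{cor:balls}
Let $Z=\{|w|<1,\ |t|<1,\ |\zeta|<1\}\subset\R^5$ and let $m\geq2$. There are smooth minimal hypersurfaces, properly embedded in the convex set $Z$ and homeomorphic to the open $4$-ball, that have uniformly bounded volume and converge as varifolds to $X\cap Z$.
\end{corollary}

\begin{proof}
We take $Z\cap R^{-1}M$ with $R\to+\infty$. The volume bound and the convergence were proved above, so only the topology remains.

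By Theorem \ref{thm:dirichlet}(2), (3) and interpolation, $\partial_xu\to k$ uniformly as $x\to+\infty$. So, for large $R$, the set $\{x;\ x^2+u(q,x)^2<R^2\}$ is an interval $(-b(q),b(q))$, where $b$ is continuous on $\overline\Omega$ and constant on $H$. The substitution $x\mapsto\tan(\pi x/2b(q))$ induces maps on the pieces $P_j$ that agree on their common boundaries. Together they form a homeomorphism from $M\cap RZ$ onto $M\cap\{|w|<R,\ |t|<R\}$. Through $F$, the latter set is homeomorphic to
$$\{(s,t,\zeta);\ s^2+(\re\zeta^m)^2<R^2,\ |t|<R\}.$$
This is an open star-shaped subset of $\R^4$, hence a topological ball.
\end{proof}

\subsection{Final remarks}\label{subsec:remarks}

\begin{remark}
{\rm The hypersurface $M$ is not bi-Lipschitz homeomorphic to $\R^n$. If $f\colon\R^n\to M$ were such a homeomorphism, the maps $f(R\,\cdot)/R$ would subconverge to a bi-Lipschitz homeomorphism onto $X$, which is not a topological manifold. Nor is $M$ definable in an o-minimal structure, since $M\cap\{\zeta=0\}=\R^{n-4}\times H\times\{0\}$.}
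\end{remark}

\begin{remark}
{\rm The construction uses a connected hypersurface $H\subset\R^{n-1}$ with two properties: every point of $\R^{n-1}$ is within a bounded distance of $H$, and every point of $H$ is fixed by an isometry that exchanges the two sides of $H$. A plane curve with the second property has zero curvature, so it cannot have the first. For this reason the method does not reach $n=3$, the only dimension in which the topological Bernstein problem remains open.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{Allard} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{AM} S. Aryan and A. D. McWeeney, \emph{Topological half-space theorems for minimal hypersurfaces in $\R^4$}, arXiv:2607.05755.

\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969), 243--268.

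\bibitem{BDM} E. Bombieri, E. De Giorgi and M. Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. 32 (1969), 255--267.

\bibitem{CH1} J. Choe and J. Hoppe, \emph{Higher dimensional Schwarz's surfaces and Scherk's surfaces}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{CH2} J. Choe and J. Hoppe, \emph{Some minimal submanifolds generalizing the Clifford torus}, Math. Nachr. 291 (2018).

\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{In search of stable geometric structures}, arXiv:1907.03672.

\bibitem{Cui} H. Cui, \emph{Lawlor's curvature criterion and topologically trivial area-minimizing hypercones of Hsiang type}, arXiv:2610.31341.

\bibitem{dPMP} M. del Pino, M. Musso and F. Pacard, \emph{Solutions of the Allen--Cahn equation which are invariant under screw-motion}, Manuscripta Math. 138 (2012), 273--286.

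\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Hsiang} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. 118 (1983), 61--73.

\bibitem{Karcher} H. Karcher, \emph{Embedded minimal surfaces derived from Scherk's examples}, Manuscripta Math. 62 (1988), 83--114.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and quasilinear elliptic equations}, Academic Press, 1968.

\bibitem{Lawson} H. B. Lawson, Jr., \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. 92 (1970), 335--374.

\bibitem{Moise} E. E. Moise, \emph{Affine structures in $3$-manifolds. V}, Ann. of Math. 56 (1952), 96--114.

\bibitem{Munkres} J. Munkres, \emph{Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960), 521--554.

\bibitem{Pacard} F. Pacard, \emph{Higher dimensional Scherk's hypersurfaces}, J. Math. Pures Appl. 81 (2002), 241--258.

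\bibitem{SdS} J. E. Sampaio and E. C. da Silva, \emph{On the Moser's Bernstein Theorem}, arXiv:2312.01141.

\bibitem{SS81} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem{SS83} R. Schoen and L. Simon, \emph{Regularity of simply connected surfaces with quasiconformal Gauss map}, Seminar on minimal submanifolds, Ann. of Math. Stud. 103, Princeton Univ. Press, 1983, 127--145.

\bibitem{Simon} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\end{thebibliography}

\end{document}
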